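\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\F}{\mathcal F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\a}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\step}[1]{\medskip\emph{#1}\quad}

\begin{document}

\title{\textbf{Algebraic rigidity of planar RWRS processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random walks in random sceneries give natural examples of K-automorphisms that are not Bernoulli. Austin proved that, in dimension one, the isomorphism class of such a system determines the entropy of its scenery. We show that in the plane it can determine the whole scenery.

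Suppose the scenery is an irreducible Anosov action of $\Z^2$ by toral automorphisms. Then every measurable isomorphism between two of these systems is affine on the fibre, up to a shift along the orbits of the action. Over simple random walk this gives a complete classification: two systems are isomorphic exactly when their defining sets of matrices are conjugate over $\Z$. The rigidity also holds for H\"older cocycles over Gibbs measures. It therefore yields real-analytic K-diffeomorphisms whose measurable isomorphism class determines the underlying manifold, and arbitrarily large finite families of them that are factors of one another but are pairwise non-isomorphic.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical overview}

Let $(Y,\nu,S)$ be a probability-preserving system, let $\s:Y\to\Z^k$ be measurable, and let $\a$ be a probability-preserving action of $\Z^k$ on $(X,\mu)$. These data define the skew product
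\[F_\a(y,x):=(Sy,\a^{\s(y)}x)\quad\text{on }(Y\times X,\nu\otimes\mu).\]
When $\s$ is the step of a random walk, this is a \textbf{random walk in random scenery} (RWRS), and $\a$ is its scenery.

Kalikow \cite{Kal} proved that simple random walk on $\Z$ in an i.i.d.\ scenery is a K-automorphism but is not Bernoulli. Rudolph \cite{Rud88} extended this to smooth examples, and den Hollander and Steif \cite{dHS} to planar walks. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} proved non-Bernoullicity for higher-rank algebraic sceneries, such as Cartan actions on tori.

It is harder to distinguish these systems from each other, because an isomorphism need not respect the projection to $Y$. For maps that do respect it, see Aaronson \cite{Aar} and Deligiannidis and Kosloff \cite{DK}. For general isomorphisms, Austin \cite{Aus} showed that the entropy of the scenery is an invariant when $k=1$. He conjectured that invariants of the kind he used are trivial for planar walks. More recently, Carrasco-Vargas \cite{CV} recovered the whole scenery, up to inversion, for a deterministic walk driven by a circle rotation.

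This leaves the question of how much of the scenery a K-automorphism of this kind can remember. If $k=1$ and the scenery is a hyperbolic toral automorphism, then the scenery is Bernoulli, so entropy is all there is to remember. We show that two commuting automorphisms behave in the opposite way. Katok, Katok and Schmidt \cite{KKS} proved that such a $\Z^2$-action is determined algebraically by its own measurable isomorphism class. We recover it from the isomorphism class of the single transformation $F_\a$.

\subsection{Statement of the main results}

An \textbf{irreducible Anosov action} is an injective homomorphism $\a:\Z^2\to\GL_d(\Z)$ which preserves no proper nonzero rational subspace and whose image contains a hyperbolic matrix. It acts on $X=\T^d$ with Haar measure $\mu$. For instance, two independent units of a totally real cubic field act in this way on $\T^3$.

A \textbf{planar walk} is a system $(Y,\nu,S,\s)$ of one of two types.
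\begin{itemize}
\item[I.] $Y=A^\Z$ for a finite generating set $A\subseteq\Z^2$, the coordinates $\omega_i$ are i.i.d.\ with mean zero and support $A$, and $\s(\omega)=\omega_0$.
\item[II.] $Y=\hat Y\times[0,1)^2$, where $\hat Y$ is a mixing subshift of finite type with the Gibbs measure of a H\"older potential, and the square has Lebesgue measure. The dynamics is
\[S(\omega,\theta)=(S\omega,\{\theta+\tau(\omega)\}),\qquad \s(\omega,\theta)=\lfloor\theta+\tau(\omega)\rfloor .\]
Here $\tau:\hat Y\to\R^2$ is H\"older, has mean zero, and depends only on the coordinates $\omega_i$ with $i\le0$. It is also \textbf{aperiodic}: for no $\xi\ne0$ is $e^{i\langle\xi,\tau\rangle}$ H\"older cohomologous to a constant.
\end{itemize}
Let $\s_n$ be the position at time $n$, and let $\Sigma$ be the limiting covariance of $\s_n/\sqrt n$. All the resulting systems $F_\a$ are K-automorphisms (Lemma \ref{lem:K}).

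\begin{thmA}
Let $F$ and $F'$ be the skew products of planar walks $\s,\s'$ with irreducible Anosov actions $\a,\a'$ on $\T^d,\T^{d'}$. Let $\Phi(y,x)=(y',x')$ be a measurable isomorphism from $F$ to $F'$. Then $d=d'$, and there are $L\in\GL_d(\Z)$ and $M\in\GL_2(\Z)$ with
\[L\a^gL^{-1}=\a'^{Mg}\quad\forall g\in\Z^2,\qquad M\Sigma M^{\mathsf T}=\Sigma'.\]
Moreover, there are a fixed point $t$ of $\a'$ and a measurable $f:Y\times X\to\Z^2$ such that almost everywhere
\[x'=\a'^{f(y,x)}(Lx+t),\qquad \s'\circ\Phi=M\s+f\circ F-f .\]
\end{thmA}

Suppose that $A_1,A_2$ generate an irreducible Anosov action. Write $F_{A_1,A_2}$ for its skew product with simple random walk on $\Z^2$. At each step this system applies one of $A_1^{\pm1},A_2^{\pm1}$, chosen uniformly at random.

\begin{corB}
$F_{A_1,A_2}$ and $F_{B_1,B_2}$ are isomorphic if and only if the sets $\{A_1^{\pm1},A_2^{\pm1}\}$ and $\{B_1^{\pm1},B_2^{\pm1}\}$ are conjugate in $\GL_d(\Z)$.
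\end{corB}

Type II contains smooth examples. Let $N_\a$ be the quotient of $\R^2\times\T^d$ by the identifications $(v+g,x)\sim(v,\a^gx)$. This is a closed solvmanifold, and $\R^2$ acts on it by translating $v$. Fix a hyperbolic automorphism $A$ of $\T^2$ and a real-analytic $\tau:\T^2\to\R^2$ which has mean zero and is aperiodic in a Markov coding of $A$. Put
\[G_\a(w,z):=(Aw,\tau(w)\cdot z)\quad\text{on }\T^2\times N_\a .\]
This is a real-analytic, volume-preserving K-diffeomorphism.

\begin{corC}
If $G_\a$ and $G_{\a'}$ are measurably isomorphic, then $\a$ and $\a'$ are conjugate over $\Z$ up to an automorphism of $\Z^2$. In particular, $N_\a$ and $N_{\a'}$ are diffeomorphic.

For every $k$ there are $k$ of these diffeomorphisms, on $7$-manifolds, such that each is a finite-to-one smooth factor of every other and no two are measurably isomorphic.
\end{corC}

Weakly isomorphic but non-isomorphic K-automorphisms were constructed by Hoffman \cite{Hof}. Two older counterexamples, due to Rudolph \cite{Rud76} and Ornstein \cite{Orn}, also occur in our explicit family.

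\begin{corD}
If $A_1,A_2\in\mathrm{SL}_3(\Z)$, then $F_{A_1,A_2}$ and $F_{-A_1,-A_2}$ have the same square but are not isomorphic. If $A_1,A_2$ are fundamental units of a totally real cubic field which is not Galois, acting on its ring of integers, then $F_{A_1,A_2}$ has no square root.
\end{corD}

\subsection{Outline of the remaining sections}

Sections \ref{sec:prob} and \ref{sec:alg} collect preliminaries. Section \ref{sec:list} shows that a corrupted record of the scenery along the walk determines $x$ up to a short list. The idea of using a sparse hierarchy of times which is cheap to describe comes from \cite{Kal} and \cite{Aus}. As in \cite{Aar,Aus}, we also use the positivity of Brownian local time.

Section \ref{sec:orbit} combines these lists with recurrence to show that the $\a'$-orbit of $x'$ depends only on $x$. Section \ref{sec:linear} shows that the resulting orbit map is asymptotically linear, much like a Kakutani equivalence in the sense of del Junco and Rudolph \cite{dJR}. Whether the rigidity of \cite{KKS} survives Kakutani equivalence is asked in \cite{KKVW}; a model for results of that kind is Ratner's theorem on time changes \cite{Rat}.

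Section \ref{sec:leaves} shows that our orbit map respects the Lyapunov foliations. It adapts the device of Katok and Spatzier \cite{KS} of moving along the kernel of a Lyapunov functional. Section \ref{sec:end} assembles the foliations, in the manner of \cite{KNT}, and completes the proofs. Section \ref{sec:questions} lists some questions.

\section{Preliminaries: probability}\label{sec:prob}

The letters $c$ and $C$ denote positive constants which may change from line to line. We give the plane of each walk the Euclidean norm in which its covariance is the identity. We write $b$ for the corresponding standard Brownian motion and $\D$ for the unit disc.

Let $\F_n$ be generated by the symbols $\omega_i$ with $i<n$, together with $\theta$ in type II. Then $\F_n=S^{-n}\F_0$, and $\s_n$ is $\F_n$-measurable for $n\ge0$. We use the following classical facts. All conditional estimates are uniform in the conditioning.
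\begin{itemize}
\item[(W1)] The steps are bounded, and $\sE[\max_{t\le n}|\s_t|\mid\F_0]\le C\sqrt n$. The process $\s_{\lfloor nt\rfloor}/\sqrt n$ converges in law to $b$, both conditionally on $\F_0$ and under any probability absolutely continuous with respect to $\nu$.
\item[(W2)] For a unit linear functional $\chi$, the distribution function of $\chi(\s_n)/\sqrt n$ given $\F_0$ is within $C/\sqrt n$ of the standard normal one.
\item[(W3)] One has $\nu(\s_n=g\mid\F_0)\le C/n$ and $\sum_{n\le N}\nu(\s_n=0)\ge c\log N$ for large $N$. There is a finite $\Lambda\subseteq\Z^2$ with the following property. If $U$ is independent and uniform on $\Lambda$, then the law of $\s_n+U$ given $\F_0$ is within $o(1)$ of that of $\lfloor b_n\rfloor$ in total variation.
\item[(W4)] The map $(y,g)\mapsto(Sy,g+\s(y))$ of $Y\times\Z^2$ is conservative and ergodic.
\item[(W5)] Any word $\omega_0\cdots\omega_k$ has conditional probability given $\F_0$ at most $C$ times its probability. The $\s$-algebra $\bigcap_n\F_{-n}$ is trivial.
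\end{itemize}
For type I see \cite{Spi}; the set $\Lambda$ is a transversal of the group generated by $A-A$. For type II one has $\Lambda=\{0\}$. These are then the limit theorems for $\tau$ given by twisted transfer operators \cite{GH,AD}, the Gibbs property \cite{Bow}, and the ergodicity of the $\R^2$-extension \cite{Gui}. The change of measure in (W1) is in \cite{Zwe}.

\section{Preliminaries: algebraic actions}\label{sec:alg}

\subsection{Lyapunov functionals}

For an irreducible Anosov action, $\mathbb Q[\a]$ is a number field of degree $d$. Its archimedean places give a splitting $\R^d=\bigoplus_jE_j$ with $d_j:=\dim E_j\in\{1,2\}$. Every invariant subspace is a sum of some of the $E_j$.

The matrix $\a^g$ acts on $E_j$ as a real or complex scalar of modulus $e^{\chi_j(g)}$. The linear functionals $\chi_j$ are nonzero, they span the dual plane, and $\sum_jd_j\chi_j=0$. Hence they lie on at least three rays, $d\ge3$, and $\max_j\chi_j(g)\ge c|g|$. For $g\ne0$, no eigenvalue of $\a^g$ is a root of unity. So $\a$ is mixing and essentially free, and each $\a^g$ with $g\ne0$ is ergodic.

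Write $|v|=\max_j|v_j|$ for $v\in\R^d$, and $\|x\|$ for the induced distance from $x\in X$ to $0$. The product formula gives $\prod_j|\xi_j|^{d_j}\ge c$ for nonzero $\xi\in\Z^d$. Therefore
\begin{equation}\label{eq:liou}
|\xi_j|\ge c|\xi|^{1-d}\quad\forall j,\qquad\text{and}\qquad|\a^g\xi|\ge ce^{c|g|}|\xi|^{1-d}.
\end{equation}
The same holds for the transposed action on characters.

Using Fej\'er kernels, the indicator of a set of diameter $\delta$ in $X$ can be majorized by a non-negative trigonometric polynomial with frequencies $O(1/\delta)$ and integral $O(\delta^d)$.

\begin{lem}\label{lem:mix}
If $Q,\tilde Q$ are cubes of side $e^{-s}$, where $s\ge1$, and $|g|\ge Cs$, then $\mu(Q\cap\a^{-g}\tilde Q)\le C\mu(Q)\mu(\tilde Q)$.
\end{lem}
\begin{proof}
Majorize both indicators. By \eqref{eq:liou}, only the constant terms contribute to the integral of the product.
\end{proof}

\begin{lem}\label{lem:K}
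$F_\a$ is a K-automorphism, and in particular is ergodic.
\end{lem}
\begin{proof}
Let $\mathcal G$ be generated by $\F_0$ and $x$. It increases under the dynamics and generates. Let $u$ be bounded on $Y$ and let $e$ be a nontrivial character of $X$. The characters $e\circ\a^g$ are distinct, so (W3) gives $\|\sE[(ue)\circ F_\a^n\mid\mathcal G]\|_2^2\le C\|u\|_\infty^2/n$. Functions of $y$ alone are handled by (W5). So the tail of $\mathcal G$ is trivial.
\end{proof}

\subsection{Boxes and probes}

For a compact convex $K\subseteq\R^2$ containing $0$, put
\[a_j(K):=\max_K\chi_j,\qquad W(K):=\sum_jd_ja_j(K),\qquad B(K):=\{v:|v_j|\le e^{-a_j(K)}\ \forall j\}.\]
The box $B(K)$ has volume $ce^{-W(K)}$, and $|\a^gv|\le1$ whenever $g\in K$ and $v\in B(K)$.

Now suppose that $0$ is interior to $K$, write $a_j=a_j(K)$, and fix $\rho\ge1$. A point $g\in\Z^2$ is a \textbf{$(j,r)$-probe} if
\[\chi_i(g)\le a_i\rho r\quad\forall i,\qquad\text{and}\qquad\chi_j(g)\ge a_j\rho(r-2).\]

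\begin{lem}\label{lem:probe}
Let $\delta:=\exp(-3\rho\max_ja_j)$. Suppose that, for all but $k$ of the pairs $(j,r)$ with $0\le r<m$, we are given a $(j,r)$-probe $g_{j,r}$ and a point $z_{j,r}\in X$. Then
\[\{x:\|\a^{g_{j,r}}x-z_{j,r}\|\le\delta\text{ for all the given pairs}\}\]
can be covered by $e^{C(m+k\rho)}$ translates of $B(\rho mK)$. Here $C$ depends only on $\a$ and $K$.
\end{lem}
\begin{proof}
Cover $X$ by $C$ translates of the unit box. For $r=0,1,\dots$ in turn, and for each $j$ in turn, we shrink the $j$th radius of the boxes from $e^{-a_j\rho r}$ to $e^{-a_j\rho(r+1)}$. Without a probe, this multiplies the number of boxes by at most $e^{C\rho}$.

Suppose we have a probe $g$. The image of a current box under $\a^g$ has diameter at most $2$, so it meets at most $C$ lifts of the $\delta$-ball around $z_{j,r}$. Each lift confines the $j$th coordinate to a ball of radius $\delta e^{-\chi_j(g)}\le e^{-a_j\rho(r+1)}$. So the number of boxes is multiplied by at most $C$.
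\end{proof}

\section{Recovering the scenery from a corrupted record}\label{sec:list}

\begin{prop}\label{prop:list}
There are $\beta,\delta,\eps,q>0$ such that, for every large power of two $N$, there is an event $G_N\in\F_N$ with the following properties.
\begin{itemize}
\item[i)] $\nu(G_N\mid\F_{\lfloor N^{1/3}\rfloor})\ge q$.
\item[ii)] Partition $X$ into cubes of side $1/\lceil e^{\beta\sqrt N}\rceil$, and let $z_0,\dots,z_{N-1}\in X$ be arbitrary. Then at most $e^{\beta\sqrt N/2}$ of the cubes contain a point $x$ such that, for some $y\in G_N$,
\[\|\a^{\s_t(y)}x-z_t\|\le\delta\quad\text{for at least $(1-\eps)N$ times }t\in[0,N).\]
\end{itemize}
\end{prop}

We first need a regularity estimate for occupation measures. Let $\hat\chi_j:=\chi_j/|\chi_j|$, fix $j$, and put $s_t:=\hat\chi_j(\s_t)$. A \textbf{bin} of length $\ell$ is an interval $J=[i\ell,(i+1)\ell)$ with $i\in\Z$. Its two halves are $J^-$ and $J^+$. For an interval of times $Q$, put
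\[o_Q(J):=\#\{t\in Q:s_t\in J\},\qquad\Delta(Q,\ell):=\sum_{|J|=\ell}|o_Q(J^-)-o_Q(J^+)|.\]

\begin{lem}\label{lem:occ}
If $|Q|=n$ and $1\le\ell\le\sqrt n$, then
\[\sE[\Delta(Q,\ell)\mid\F_{\min Q}]\le Cn\big(\ell^{-1/2}+(\ell/\sqrt n)^{1/3}\big).\]
\end{lem}
\begin{proof}
Let $e_J:=1_{J^-}-1_{J^+}$. By (W2) and the smoothness of the Gaussian density,
\[|\sE[e_J(s_{t+u})\mid\F_t]|\le C\big(u^{-1/2}+\min\{1,\ell^2/u\}\big).\]
Expanding the square and summing over $t$ and $u$ gives
\[\sE\Big[\sum_J\Big(\sum_{t\in Q}e_J(s_t)\Big)^2\Bigm|\F_{\min Q}\Big]\le Cn\big(\sqrt n+\ell^2\log(en/\ell^2)\big).\]
By (W1), the expected number of bins visited is at most $C\sqrt n/\ell$. The Cauchy--Schwarz inequality now gives the bound $Cn\big(\ell^{-1}+\ell n^{-1/2}\log(en/\ell^2)\big)^{1/2}$, which suffices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:list}]
Put $R:=\sqrt N$ and $\beta:=\min_j|\chi_j|$. We use probes for $K=\D$. Fix a small $\eta>0$, depending only on $\a$, to be specified in Step 4.

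\step{Step 1: The shape of the walk.}
Let $\mathcal S_j:=\{v:\hat\chi_j(v)\ge\hat\chi_i(v)\ \forall i\}$. This cone contains an open cone around the direction that maximizes $\hat\chi_j$. Choose dyadic intervals $\bar I_j\subseteq(0,1)$ of equal length, one for each $j$, whose closures are disjoint and avoid $0$.

With positive probability the following holds for every $j$: during $\bar I_j$, the path $b$ stays in the interior of $\mathcal S_j$, and $\hat\chi_j(b)$ takes values below $\eta$ and above $1$. Brownian local time is continuous, and it is positive on the interior of the range \cite[Chapter 22]{Kbg}. So there are $q,\kappa>0$ such that, with probability more than $3q$, the local time of $\hat\chi_j(b)$ during $\bar I_j$ also exceeds $2\kappa$ on $[\eta,1]$, for every $j$.

Let $I_j:=N\bar I_j\cap\Z$. Fix any $\zeta>0$. By (W1), once $N$ is large, the following holds with probability at least $2q$ given $\F_{\lfloor N^{1/3}\rfloor}$. For every $j$, the walk stays in $\mathcal S_j$ during $I_j$, and
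\begin{equation}\label{eq:occlow}
o_{I_j}(J)\ge\kappa R|J|\quad\text{for every interval }J\subseteq[\eta R,R]\text{ with }|J|\ge\zeta R/2 .
\end{equation}

\step{Step 2: The hierarchy.}
Let $\rho$ be a large power of two. Put $\ell_k:=2^k\rho$ for $0\le k\le k_1$, where $\ell_{k_1}\in(\zeta R/2,\zeta R]$. Put $n_0:=1$, and $n_k:=\min\{\ell_k^4,|I_j|\}$ for $k\ge1$. For large $N$ we have $n_{k_1}=|I_j|$. A \textbf{$k$-block} is a dyadic subinterval of $I_j$ of length $n_k$, and a \textbf{$k$-bin} is a bin of length $\ell_k$.

Let $\Delta_j$ be the sum of $\Delta(Q,\ell_k)$ over all $k\ge1$ and all $k$-blocks $Q\subseteq I_j$. If $\zeta$ is small, Lemma \ref{lem:occ} bounds its expectation given $\F_{\lfloor N^{1/3}\rfloor}$ by $CN(\rho^{-1/3}+\zeta^{1/3})$.

Put $\eps:=\eta\kappa/2$. Choose $\zeta\le\eta$ so small and $\rho$ so large that, with conditional probability at least $1-q$, we have $\Delta_j\le\eps N$ for every $j$. Require also that $\rho^{-1}\log\rho\le\eta$. Let $G_N$ be the intersection of this event with that of Step 1. Then (i) holds.

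\step{Step 3: Finding probes among the uncorrupted times.}
Let $y\in G_N$, let $P\subseteq[0,N)$ contain at least $(1-\eps)N$ times, and fix $j$. For a $0$-bin $J$, put $\err(\{t\},J):=0$ if $t\in P$ and $s_t\in J$, and put $\err(\{t\},J):=1$ otherwise. For a $k$-block $Q$ and a $k$-bin $J$, define recursively
\[\err(Q,J):=\frac12\sum_{J'\in\{J^-,J^+\}}\min_{Q'\subseteq Q}\err(Q',J'),\]
where $Q'$ runs over $(k-1)$-blocks. A minimum is at most the average with weights $o_{Q'}(J')$. Also $\frac12o_Q(J)\le o_Q(J')+\frac12|o_Q(J^-)-o_Q(J^+)|$. Hence
\[o_Q(J)\err(Q,J)\le\sum_{J',Q'}o_{Q'}(J')\err(Q',J')+|o_Q(J^-)-o_Q(J^+)|.\]
Summing over all blocks, bins and generations gives
\[\sum_{k_1\text{-bins }J}o_{I_j}(J)\err(I_j,J)\le|I_j\setminus P|+\Delta_j\le\eta\kappa N .\]
By \eqref{eq:occlow}, the sum of $|J|\err(I_j,J)$ over the $k_1$-bins in $[\eta R,R]$ is at most $\eta R$.

Starting from each of these bins, follow the minimizing blocks down the hierarchy. This assigns a time $t$ to every $0$-bin inside it. Outside a set of $0$-bins of total length at most $4\eta R$ in $[0,R]$, we obtain a time $t\in P$ with $s_t$ in the given bin. If that bin is $[\rho(r-2),\rho(r-1))$, then $\s_t$ is a $(j,r)$-probe, because $\s_t\in\mathcal S_j$.

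\step{Step 4: Counting.}
We count the possible collections of pairs $(t,\s_t)$ produced in Step 3, as $y$ and $P$ vary. Record $\s_{\min I_j}$ for each $j$. For each $k$-bin with $k<k_1$, record the position of its block $Q'$ within the parent block $Q$, and the displacement $\s_{\min Q'}-\s_{\min Q}$. This allows at most $C\ell_{k+1}^{12}$ possibilities. Finally, record which $0$-bins were successful. The logarithm of the number of records is at most
\[C\log N+C\sum_k\frac R{\ell_k}\log\ell_{k+1}\le C\eta R\]
for large $N$.

Take $\delta$ from Lemma \ref{lem:probe}. For $x$ and $y$ as in (ii), apply Step 3 to the set $P$ of times at which the stated inequality holds. By Lemma \ref{lem:probe}, the points $x$ which give a fixed record can be covered by $e^{C\eta R}$ translates of $B(R\D)$. Each translate meets at most $C$ cubes. These constants $C$ do not depend on $\eta$, so (ii) holds once $\eta$ is small enough.
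\end{proof}

\section{Isomorphisms preserve the orbit of the scenery}\label{sec:orbit}

From now on we assume the hypotheses of Theorem A. We use $\Phi$ to identify both systems with a single system $(\Omega,\sP,F)$, on which $y,x,y',x'$ are random variables. Primed symbols refer to the second walk and the second action.

\begin{prop}\label{prop:orbit}
There are measurable maps $\psi:X\to X'$ and $f:\Omega\to\Z^2$ such that $x'=\a'^f\psi(x)$ almost surely. Moreover $\psi_*\mu\ll\mu'$, and there is a cocycle $c:\Z^2\times X\to\Z^2$ such that
\begin{equation}\label{eq:coc}
\psi(\a^gx)=\a'^{c(g,x)}\psi(x),\qquad\s'_n=c(\s_n,x)+f\circ F^n-f .
\end{equation}
\end{prop}

\begin{proof}
The main task is to show that $\s'_n$ is tight at the times when $\s_n=0$.

\step{Step 1: Lists.}
Take $\beta,\delta,\eps,q$ from Proposition \ref{prop:list}. By Lusin's theorem there is a compact $Z\subseteq Y'\times X'$, of measure more than $1-\eps/4$, on which $x$ is a continuous function of $(y',x')$. In type II we also keep $\theta'$ away from the boundary of the square on $Z$.

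An \textbf{$N$-atom} is a subset of $\Omega$ obtained by specifying
\begin{itemize}
\item the symbols $\omega'_i$ for $-w\le i<N+w$,
\item a square of side $1/w$ containing $\theta'$, in type II, and
\item a cube of side $1/\lceil e^{C_1N}\rceil$ containing $x'$.
\end{itemize}
We can fix $w$ and $C_1$ so large that the following holds for all large $N$. If $p,\tilde p$ lie in one atom, $0\le t<N$, and $F^tp,F^t\tilde p\in Z$, then $\|x(F^tp)-x(F^t\tilde p)\|\le\delta$. Indeed, the two primed walks are at the same position at time $t$. In type II this holds because the sums of $\tau'$ differ by an amount which is exponentially small in $w$, uniformly in $t$. So $F^tp$ and $F^t\tilde p$ are close in $Y'\times X'$.

Call $p$ \textbf{$N$-regular} if $F^tp\in Z$ for at least $(1-\eps/2)N$ times $t\in[0,N)$. The \textbf{list} of an atom consists of those cubes from Proposition \ref{prop:list} that contain $x(p)$ for some $N$-regular $p$ in the atom with $y(p)\in G_N$. Take $z_t:=x(F^tp_0)$ for one such point $p_0$. Then Proposition \ref{prop:list} shows that each list has at most $e^{\beta\sqrt N/2}$ members.

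For a cube $Q$, let $\pi(Q)$ be the total probability of the atoms whose lists contain $Q$. Then $\sum_Q\pi(Q)\le e^{\beta\sqrt N/2}$. Call $Q$ \textbf{popular} if $\pi(Q)>e^{-\beta\sqrt N}$. Since $d\ge3$, the popular cubes have total measure at most $e^{-3\beta\sqrt N/2}$.

Call two atoms \textbf{linked} if their lists share a cube which is not popular. Then
\begin{equation}\label{eq:link}
\sum_{A,\tilde A\text{ linked}}\sP(A)\sP(\tilde A)\le\sum_{Q\text{ not popular}}\pi(Q)^2\le e^{-\beta\sqrt N/2}.
\end{equation}

\step{Step 2: Two estimates.}
Let $|D|\ge C_2N$, where $C_2$ is large. The event $\s'_n=D$ then forces $n\ge4(N+w)$. Consider the event that $p\in A$, $F^np\in\tilde A$ and $\s'_n=D$. It is the product of an event for $y'$ and an event for $x'$. Apply (W3) between the times $N+w$ and $n-w$, then (W5), and apply Lemma \ref{lem:mix} to $x'$. This bounds its probability by $C\sP(A)\sP(\tilde A)/n$, where $C$ depends on $w$. So \eqref{eq:link} gives
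\begin{equation}\label{eq:est1}
\sP(\s'_n=D,\text{ the $N$-atoms of $p$ and $F^np$ are linked})\le\frac Cne^{-\beta\sqrt N/2}.
\end{equation}

Next, let $N_i:=2^{3^i}$, so that $N_i^{1/3}=N_{i-1}$. For large $k$, let $\mathcal I_k(y)$ be the set of $i\in(k/2,k]$ for which $y\in G_{N_i}$. Condition first on $\F_n$ and then on $\F_{N_k}$, using Proposition \ref{prop:list}(i) and (W3). For $n\ge2N_k$ this gives
\begin{equation}\label{eq:est2}
\sP\big(\s_n=0,\ \mathcal I_k(y)\cap\mathcal I_k(S^ny)=\emptyset\big)\le\frac Cn\sE(1-q)^{|\mathcal I_k|}\le\frac Cn(1-q^2)^{k/2}.
\end{equation}

\step{Step 3: Tightness at returns.}
Let $\Omega_l$ be the set of $p$ such that, for every $i\ge l$, the point $p$ is $N_i$-regular and $x(p)$ lies in no popular cube of scale $N_i$. The ergodic theorem and the Borel--Cantelli lemma give $\sP(\Omega_l)\to1$.

Suppose that $\s_n=0$ and $p,F^np\in\Omega_l$. Then $x(F^np)=x(p)$. So if $k\ge2l$ and $i\in\mathcal I_k(y)\cap\mathcal I_k(S^ny)$, then the $N_i$-atoms of $p$ and $F^np$ are linked. By \eqref{eq:est1} and \eqref{eq:est2},
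\begin{multline*}
\sP\big(\s_n=0,\ \ p,F^np\in\Omega_l,\ \ C_2N_k\le|\s'_n|<C_2N_{k+1}\big)\\
\le\frac Cn\Big((1-q^2)^{k/2}+kN_{k+1}^2\exp\big(-\tfrac\beta2N_{\lfloor k/2\rfloor}^{1/2}\big)\Big).
\end{multline*}
The bracket is summable in $k$.

Let $V_N:=\#\{1\le n\le N:\s_n=0\}$. By (W3), $\sE V_N\ge c\log N$ and $\|V_N\|_2\le C\log N$. The last bound also holds for returns in negative time. By the Cauchy--Schwarz inequality, the returns $n\le N$ for which $p$ or $F^np$ lies outside $\Omega_l$ have expected number at most $C\,\sP(\Omega\setminus\Omega_l)^{1/2}\log N$. Choosing $l$ large and then $D_0$ large, we obtain
\begin{equation}\label{eq:tight}
\sE\,\#\{1\le n\le N:\s_n=0,\ |\s'_n|\le D_0\}\ge c\log N\quad\text{for all large }N.
\end{equation}

\step{Step 4: The orbit map.}
This step is a standard coboundary argument; compare \cite{Sch}. Let $F_0$ be $F$ stopped at the first return of $\s_n$ to $0$. By (W4) it has the form $S_0\times\mathrm{id}$ on $Y\times X$, where $S_0$ is ergodic and preserves $\nu$. Let $\xi_i$ be the value of $\s'_n$ at the $i$th return.

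We have $\sE[V_N;V_N>C'\log N]\le(C/C')\log N$. So, for large $C'$, \eqref{eq:tight} gives
\[\sum_{i\le C'\log N}\sP(|\xi_i|\le D_0)\ge c\log N .\]
By the mean ergodic theorem, the map $(p,h)\mapsto(F_0p,h+\xi_1(p))$ has a nonzero invariant function $u\in L^2(\Omega\times\Z^2)$.

On the set where $u(p,\cdot)\ne0$, let $f(p)$ be the lexicographically least maximizer of $|u(p,\cdot)|$. This set is $F_0$-invariant, and on it $f\circ F_0=f+\xi_1$. So $\a'^{-f}x'$ is $F_0$-invariant there, and hence is a function $\psi(x)$. This proves the first assertion for $x$ in some set $X_*$ of positive measure.

For almost every other $x$, choose $g(x)$ measurably with $\a^{g(x)}x\in X_*$, and put $\psi(x):=\psi(\a^{g(x)}x)$. The walk almost surely visits $g(x)$, so $x'$ lies in the orbit of $\psi(x)$. Since the walk visits every $g$, the map $\psi$ sends orbits into orbits. Since $x'$ has law $\mu'$, we have $\psi_*\mu\ll\mu'$. Now \eqref{eq:coc} follows from freeness.
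\end{proof}

By symmetry there is also $\psi':X'\to X$ such that $x$ lies in the orbit of $\psi'(x')$. Hence
\begin{equation}\label{eq:inv}
\psi'(\psi(x))=\a^{e(x)}x\quad\text{for some measurable }e:X\to\Z^2 .
\end{equation}

\section{The orbit map at large scales}\label{sec:linear}

Let $\mathcal O$ be the compact set of linear isometries from the first plane to the second. These are the matrices $M$ with $M\Sigma M^{\mathsf T}=\Sigma'$. For $R\ge1$ put
\[\varphi_R^x(v):=c(\lfloor Rv\rfloor,x)/R\qquad(v\in\R^2).\]
We give such maps the metrizable topology of local convergence in measure.

\subsection{Limits are isometries}

\begin{lem}\label{lem:iso}
For almost every $x$, the distance from $\varphi^x_R$ to $\mathcal O$ tends to $0$ as $R\to\infty$.
\end{lem}
\begin{proof}
Let $\sP_x$ be the conditional measure given $x$. The variable $x$ lies in a countable set determined by $x'$, and $y'$ is independent of $x'$. So the joint law of $(y',x)$ is absolutely continuous with respect to $\nu'\otimes\mu$. Hence, for almost every $x$, the invariance principle (W1) holds for $\s'$ under $\sP_x$.

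Put $u:=|f|+\max_{g\in\Lambda}|c(g,x)|$. By the ergodic theorem and Fubini's theorem, almost every $x$ also satisfies
\[\int_0^1\sE_x\min\{1,u\circ F^{\lfloor R^2t\rfloor}/R\}\,dt\to0 .\]
Fix such an $x$ and a sequence $R\to\infty$. After passing to a subsequence, the integrand tends to $0$ at two fixed times $0<s<t$.

Let $U,\tilde U$ be independent and uniform on $\Lambda$. By \eqref{eq:coc},
\[R^{-1}\big(c(\s_{\lfloor R^2s\rfloor}+U,x),\ c(\s_{\lfloor R^2t\rfloor}+\tilde U,x)\big)\]
converges in law to $(b'_s,b'_t)$. Under $\sP_x$ the law of $y$ is $\nu$. So two applications of (W3) let us replace the arguments of $c$ by $\lfloor Rb_s\rfloor$ and $\lfloor Rb_t\rfloor$. Therefore $(\varphi^x_R(b_s),\varphi^x_R(b_t))$ converges in law to $(b'_s,b'_t)$.

Pass to a further subsequence along which $\varphi_R^x$ converges to a Young measure. This is a probability kernel $v\mapsto\pi_v$ such that $h\circ\varphi^x_R\to\int h\,d\pi_v$ weak$^*$ in $L^\infty(\R^2)$, for every bounded continuous $h$. Given $(b_s,b_t)$, draw $w_s$ from $\pi_{b_s}$ and $w_t$ from $\pi_{b_t}$ independently. Since $(b_s,b_t)$ has a density, $(w_s,w_t)$ has the law of $(b'_s,b'_t)$.

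Let $\varphi(v)$ be the mean of $\pi_v$. The variables $\varphi(b_s)$ and $\varphi(b_t)$ are centred, and $b_s,b_t$ have correlation $\sqrt{s/t}$. Expansion in Hermite polynomials (Gebelein's inequality) gives
\[2s=\sE\langle w_s,w_t\rangle=\sE\langle\varphi(b_s),\varphi(b_t)\rangle\le\sqrt{s/t}\,\|\varphi(b_s)\|_2\|\varphi(b_t)\|_2\le\sqrt{s/t}\,\sqrt{2s}\sqrt{2t}=2s .\]
Equality in the first inequality forces $\varphi$ to be linear. Equality in the second forces $\pi_v=\delta_{\varphi(v)}$ almost everywhere. So $\varphi^x_R\to\varphi$ along the subsequence. Finally $\varphi\in\mathcal O$, because $\varphi(b_s)$ has the law of $b'_s$.
\end{proof}

Let $\mathcal M(x)\subseteq\mathcal O$ be the set of limit points of $\varphi_R^x$. It is connected, because $\varphi^x_R$ depends continuously on $R$. The cocycle identity gives $\mathcal M(\a^gx)=\mathcal M(x)$.

\begin{lem}\label{lem:unif}
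For every $\eps>0$ there is a compact $X_\eps$ with $\mu(X_\eps)>1-\eps$, on which $\psi$ is continuous, and such that:
\begin{itemize}
\item[i)] $|c(g,x)|\le C_\eps|g|$ whenever $x,\a^gx\in X_\eps$;
\item[ii)] if $\varphi_R^x\to M$ along a sequence, then along that sequence $c(g,x)=Mg+o(R)$, uniformly over those $g=O(R)$ with $\a^gx\in X_\eps$.
\end{itemize}
\end{lem}
\begin{proof}
By the theorems of Lusin and Egorov, we can arrange that on $X_\eps$ the map $\psi$ is continuous, each $c(g,\cdot)$ is bounded, and the convergence in Lemma \ref{lem:iso} is uniform. We use the identity
\begin{equation}\label{eq:tri}
c(g,x)=c(h,x)-c(h-g,\a^gx).
\end{equation}
For (i), let $|g|$ be large. All but a small fraction of the $h$ with $|h|,|h-g|\le2|g|$ make both terms on the right at most $3|g|$ in norm. For (ii), fix $\eta>0$. For large $R$, most $h$ within $\eta R$ of $g$ satisfy both $|c(h,x)-Mh|\le\eta R$ and $|c(h-g,\a^gx)|\le2\eta R$.
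\end{proof}

\subsection{The limit is unique}

Lemma \ref{lem:iso} still allows the limit to rotate slowly as $R$ grows. We exclude this by counting boxes.

\begin{lem}\label{lem:W}
For almost every $x$ and every $M\in\mathcal M(x)$, one has $W(K)\le W'(MK)$ for all compact convex $K$ containing $0$.
\end{lem}
\begin{proof}
By \eqref{eq:inv}, $\psi$ is injective on each level set of $e$. Choose a compact $X_0\subseteq X_{1/2}$ of positive measure on which $\psi$ is injective, and hence a homeomorphism onto its image.

Let $K,K'$ be convex lattice polygons with $0$ in their interiors and $W'(K')<W(K)$. We show that for almost every $x\in X_0$, no $M\in\mathcal M(x)$ maps $K$ into the interior of $K'$. The lemma then follows by approximation, scaling and the invariance of $\mathcal M$.

Fix $\eta>0$ and a large integer $\rho$. Let $v_j$ be a vertex of $K$ which maximizes $\chi_j$, and let $\D_0\subseteq K$ be a disc centred at $0$. For $r\ge1$, every lattice point of $\rho(r-1)v_j+\rho\D_0$ is a $(j,r)$-probe and lies in $\rho rK$. If $\rho$ is large, then outside a set of $x$ of arbitrarily small measure there is some $g\in\rho\D_0$ with $\a^gx\in X_0$. Apply the ergodic theorem to each $\a^{\rho v_j}$. It follows that for almost every $x$ and all large $m$, all but $\eta m$ of the pairs $(j,r)$ with $r<m$ have such a probe $g_{j,r}$ with $\a^{g_{j,r}}x\in X_0$.

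Put $R:=\rho m$. Let $Z_m$ be the set of $x\in X_0$ for which these probes can be chosen so that $c(g_{j,r},x)\in RK'$ for all of them. If some $M\in\mathcal M(x)$ maps $K$ into the interior of $K'$, then Lemma \ref{lem:unif}(ii) puts $x$ in $Z_m$ for infinitely many $m$. So it suffices to prove that $\sum_m\mu(Z_m)<\infty$.

Take $\delta$ from Lemma \ref{lem:probe}. Choose $\delta'$ so that points of $X_0$ are $\delta$-close whenever their images under $\psi$ are $2\delta'$-close. Classify the points of $Z_m$ by three pieces of data.
\begin{itemize}
\item The probes. There are at most $(C\rho)^{Cm}$ possibilities.
\item The values $c(g_{j,r},x)$. For consecutive probes with the same $j$, at indices $r<\tilde r$, these values differ by at most $C\rho(\tilde r-r)$, by Lemma \ref{lem:unif}(i). So there are again at most $(C\rho)^{Cm}$ possibilities.
\item A translate of $\delta'B'(RK')$ containing $\psi(x)$. A family of $C_{\delta'}e^{RW'(K')}$ translates suffices.
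\end{itemize}
If $x,\tilde x$ are in one class and $g$ is one of its probes, then $\psi(\a^gx)$ and $\psi(\a^g\tilde x)$ are $2\delta'$-close. Hence $\a^gx$ and $\a^g\tilde x$ are $\delta$-close. Applying Lemma \ref{lem:probe} to each class gives
\[\mu(Z_m)\le C_{\delta'}\exp\Big(R\big(W'(K')-W(K)+C\eta+C\rho^{-1}\log\rho\big)\Big).\]
This is summable if $\eta$ is small and $\rho$ is large.
\end{proof}

\begin{prop}\label{prop:M}
There is $M\in\mathcal O$ such that the rays $\R_+\chi_j$ coincide, as a set, with the rays $\R_+(\chi'_i\circ M)$. The sets in Lemma \ref{lem:unif} can be chosen so that
\begin{equation}\label{eq:LLN}
c(g,x)=Mg+o(|g|)\quad\text{uniformly for }x,\a^gx\in X_\eps .
\end{equation}
In particular, $c(g,\cdot)=Mg+o(|g|)$ in probability.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:W} to the unit disc, and do the same for $\Phi^{-1}$. This gives $W(\D)=W'(\D')$.

The quantity $W(K)$ is the integral of the support function of $K$ against the measure $\sum_jd_j|\chi_j|\delta_{\hat\chi_j}$ on the unit circle. The total mass of this measure is $W(\D)$. So, for $M\in\mathcal M(x)$, the two sides of $W(K)\le W'(MK)$ have the same average over all rotations of $K$. By continuity, equality holds for every $K$. Differences of support functions are dense in the continuous functions on the circle, so $M$ identifies the two measures. This gives the assertion about rays.

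Only finitely many isometries can identify these finitely supported measures. So the connected set $\mathcal M(x)$ is a single point, and this point is constant by ergodicity. Now make the convergence $\varphi^x_R\to M$ uniform on $X_\eps$. Then \eqref{eq:tri}, for a typical $h=O(|g|)$, gives \eqref{eq:LLN}.
\end{proof}

\section{The orbit map respects Lyapunov foliations}\label{sec:leaves}

A \textbf{coarse space} $E$ is the sum of all the $E_j$ whose functionals lie on one ray. Its \textbf{partner} $E'$ is the primed coarse space whose ray corresponds to this one under $M$.

\begin{prop}\label{prop:leaves}
If $E$ is a coarse space and $u\in E$, then for almost every $x$ there are $D\in\Z^2$ and $u'\in E'$ such that
\begin{equation}\label{eq:rel}
\psi(x+u)=\a'^D(\psi(x)+u').
\end{equation}
\end{prop}

Observe that if \eqref{eq:rel} holds for $(x,u,D,u')$, then for every $g$ it also holds for
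\begin{equation}\label{eq:push}
\big(\a^gx,\ \ \a^gu,\ \ D+c(g,x+u)-c(g,x),\ \ \a'^{c(g,x)}u'\big).
\end{equation}
We first use entropy to find some solutions of \eqref{eq:rel}. We then move them by \eqref{eq:push} until $u$ becomes independent of $x$.

In the next two lemmas, $a\in\Z^2$ satisfies $\chi_j(a)\ne0$ for all $j$. We write $E^+$ and $E'^+$ for the expanding subspaces of $\a^a$ and of $\a'^{Ma}$. Since $Ma$ is not yet known to be integral, the latter means the sum of the $E'_i$ with $\chi'_i(Ma)>0$.

\subsection{Finding related pairs}

\begin{lem}\label{lem:pairs}
Suppose that $\chi_j(a)>0$. Then there is a random quadruple $(x,u,D,u')\in X\times E^+\times\Z^2\times E'^+$ which satisfies \eqref{eq:rel} and has $u_j\ne0$ almost surely. The law of $x$ is equivalent to $\mu$, and the law of $x+u$ is absolutely continuous.
\end{lem}
\begin{proof}
Let $T$ be the map induced by $\a^a$ on $X_{1/2}$, with return time $r(x)$. Fix $\delta_0$ smaller than the injectivity radii of both tori. Let $\mathcal Q$ be the partition of $X_{1/2}$ which records $r(x)$, the value $c(r(x)a,x)$, and cubes of diameter about $\delta_0e^{-Cr(x)}$ containing $x$ and $\psi(x)$. Here $C$ is a large constant. Since $r$ is integrable and $|c(r(x)a,x)|=O(r(x))$, this partition has finite entropy. Let $\mathcal Q^-:=\bigvee_{i\ge1}T^i\mathcal Q$ be its past.

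Suppose that $x$ and $\tilde x$ lie in one atom of $\mathcal Q^-$. Then their past return times agree; write $T^{-i}x=\a^{-n_ia}x$. The short lift of $T^{-i}\tilde x-T^{-i}x$ remains $\delta_0$-short until the next return. So it is carried to the short lift at that return. Hence $\tilde x=x+u$, where $|u|\le\delta_0$ and the vectors $\a^{-n_ia}u$ are bounded. Thus $u\in E^+$.

The past values of $c$ also agree. So the same argument gives $\psi(\tilde x)=\psi(x)+u'$, where the vectors $\a'^{c(-n_ia,x)}u'$ are bounded. By \eqref{eq:LLN}, $u'\in E'^+$.

Choose $(x,\tilde x)$ from the relatively independent self-joining over $\mathcal Q^-$. We claim that $u_j\ne0$ with positive probability. Tile $\R^d$ by rectangular boxes comparable to $B([0,ka])$. Let $\mathcal B_k$ record the tile which contains the lift of $x$ to $[0,1)^d$. With $h:=W([0,a])$, we have $\mathrm H(\mathcal B_k)\ge kh-C$.

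By the lifting argument above, each cell of $\mathcal Q^{[0,k)}$ lies in a translate of $B([0,ka])$. So it meets at most $C$ cells of $\mathcal B_k$. Therefore the mutual information satisfies
\[\mathrm I(\mathcal B_k;\mathcal Q^-)\le\mathrm I(\mathcal Q^{[0,k)};\mathcal Q^-)+C=\mathrm H(\mathcal Q^{[0,k)})-k\,\mathrm h(T,\mathcal Q)+C=o(k).\]
Suppose that $u_j=0$ almost surely. Then almost every conditional measure given $\mathcal Q^-$ is supported on a bounded piece of a coset of the sum of the other expanding spaces. This gives $\mathrm H(\mathcal B_k\mid\mathcal Q^-)\le k(h-d_j\chi_j(a))+C$, which contradicts the last two bounds. The claim follows.

Condition on $u_j\ne0$. Then apply \eqref{eq:push} with an independent random $g$ whose law has full support in $\Z^2$. By ergodicity, the law of $x$ becomes equivalent to $\mu$.
\end{proof}

\subsection{Controlling the shift along the orbit}

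\begin{lem}\label{lem:D}
For all $\eps,C_0>0$ there are $D_0$ and a compact $X^1\subseteq X_\eps$ with $\mu(X^1)>1-2\eps$ such that the following holds. If \eqref{eq:rel} holds with $x,x+u\in X^1$, $u\in E^+$, $u'\in E'^+$ and $|u|,|u'|\le C_0$, then $|D|\le D_0$.
\end{lem}
\begin{proof}
We may assume that $\eps<1/10$. Fix a primed functional $\chi'$ with $c_1:=\chi'(Ma)/2>0$. Let $\rho$ be a large integer, and put $\delta:=e^{-c_1\rho/2d'}$.

\step{Step 1: A rare event.}
Given a large $D\in\Z^2$, let $N:=\lceil3\log|D|\rceil$. A \textbf{pattern} consists of a set $I\subseteq\{1,\dots,N\}$ with $|I|\ge N/3$, together with $h_i,\tilde h_i\in\Z^2$ for $i\in I$. With $h_0=\tilde h_0=0$, we require for all $i<i'$ in $I\cup\{0\}$ that
\[|h_{i'}-h_i|,\ |\tilde h_{i'}-\tilde h_i|\le C\rho(i'-i),\qquad\chi'(h_i)-\chi'(h_{i'})\ge c_1\rho .\]
There are at most $(C\rho)^{4N}$ patterns. Let $Z_D$ be the set of $z\in X'$ such that, for some pattern,
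\begin{equation}\label{eq:pat}
\|\a'^{h_i-D}z-\a'^{\tilde h_i}z\|\le\delta\qquad\forall i\in I .
\end{equation}

Fix a pattern, majorize each condition in \eqref{eq:pat} by a trigonometric polynomial, and integrate the product. A choice of frequencies $\xi_i=O(1/\delta)$ contributes only if $(\a'^{-D})^{\mathsf T}\xi=\tilde\xi$, where
\[\xi:=\sum_i(\a'^{h_i})^{\mathsf T}\xi_i,\qquad\tilde\xi:=\sum_i(\a'^{\tilde h_i})^{\mathsf T}\xi_i .\]
Suppose that some $\xi_i$ is nonzero, and take the least such $i$. By \eqref{eq:liou}, its term in $\xi$ has $\chi'$-component at least $c\delta^{d'-1}e^{\chi'(h_i)}$. The later terms contribute at most $C\delta^{-1}e^{-c_1\rho}e^{\chi'(h_i)}$, which is smaller if $\rho$ is large. So $\xi\ne0$. Since $|\xi|,|\tilde\xi|\le e^{C\rho N}$ and $N=O(\log|D|)$, the second part of \eqref{eq:liou} now rules out $(\a'^{-D})^{\mathsf T}\xi=\tilde\xi$ for large $D$.

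So only the constant terms contribute. If $\rho$ is large enough, this gives
\[\mu'(Z_D)\le(C\rho)^{4N}(C\delta)^{N/3}\le e^{-N}\le|D|^{-3}\]
for all large $D$. Since $\psi_*\mu\ll\mu'$, for almost every $x$ the point $\psi(x)$ lies in only finitely many of the sets $Z_D$.

\step{Step 2: The set $X^1$.}
Write $x_i:=\a^{-i\rho a}x$. By Step 1 and the ergodic theorem, we can choose $X^1$, $N_0$ and $D_1$ so that every $x\in X^1$ has two properties. First, $x_i\in X_\eps$ for at least $3N/4$ of the indices $1\le i\le N$, whenever $N\ge N_0$. Second, $\psi(x)\notin Z_D$ whenever $|D|\ge D_1$.

Suppose that \eqref{eq:rel} holds as in the statement, with $D$ large. Put
\[\tilde x:=x+u,\qquad z:=\psi(\tilde x),\qquad h_i:=c(-i\rho a,x),\qquad\tilde h_i:=c(-i\rho a,\tilde x).\]
Let $I$ be the set of $i\in[i_0,N]$ for which $x_i,\tilde x_i\in X_\eps$, where $i_0$ is a large constant. By \eqref{eq:LLN}, these data form a pattern, provided $\rho$ and $D$ are large. We have
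\[\psi(x_i)=\a'^{h_i-D}z-\a'^{h_i}u',\qquad\psi(\tilde x_i)=\a'^{\tilde h_i}z .\]
As $i\to\infty$ in $I$, both $\|x_i-\tilde x_i\|$ and $|\a'^{h_i}u'|$ tend to $0$, at a rate which depends only on $C_0$ and $X_\eps$. Since $\psi$ is uniformly continuous on $X_\eps$, a suitable choice of $i_0$ gives \eqref{eq:pat}. So $z\in Z_D$, which contradicts $\tilde x\in X^1$.
\end{proof}

\subsection{Moving along a wall}

\begin{proof}[Proof of Proposition \ref{prop:leaves}]
Let $\mathcal R$ be the relation consisting of the pairs $(x,\tilde x)$ with $\psi(\tilde x)\in\a'^{\Z^2}(\psi(x)+E')$. This is an $\a$-invariant Borel equivalence relation. For $u\in E$, let $m(u):=\mu\{x:(x,x+u)\in\mathcal R\}$. Then $\mathcal V:=\{u\in E:m(u)=1\}$ is an $\a$-invariant subgroup of $E$. Fix $E_j\subseteq E$. We must show that $E_j\subseteq\mathcal V$.

\step{Step 1: The group of multipliers.}
Let $\Gamma$ be the closure of $\a(\Z^2)|_E$ in $\GL(E)$. This is an abelian Lie group; let $\Gamma^0$ be its identity component. The strip $\{|\chi_j|\le1\}$ contains infinitely many lattice points, and their image in $\Gamma$ is relatively compact. Taking differences, we find $\bar g_k\to\infty$ with $\a^{\bar g_k}|_E\to\mathrm{id}$.

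This has two consequences. First, $\Gamma^0$ acts nontrivially on $E_j$. Second, every $\gamma\in\Gamma$ is the limit of $\a^{g_k}|_E$ along some sequence $g_k\to\infty$. For such a sequence, $\chi_j(g_k)$ is bounded.

Let $v$ be a unit vector in $\ker\chi_j$. For each sign, choose a lattice point $a_\pm$ close in direction to $\mp v$, with $\chi_j(a_\pm)>0$. Then every $\chi_i$ with $\chi_i(a_\pm)>0$ either lies on the ray of $\chi_j$ or satisfies $\chi_i(\pm v)<0$. Let $\lambda_\pm$ be the law given by Lemma \ref{lem:pairs} for $a_\pm$ and $j$. Let $\varpi_\pm$ be the law of the $E$-component of $u$ under $\lambda_\pm$, and put $\varpi:=\varpi_++\varpi_-$.

\step{Step 2: Making $u$ independent of $x$.}
We claim that, for every $\gamma\in\Gamma$,
\begin{equation}\label{eq:claim}
\varpi\{u:m(\gamma u)>0\text{ or }m(\gamma^{-1}u)>0\}>0 .
\end{equation}
Choose $g_k\to\infty$ with $\a^{g_k}|_E\to\gamma$, and let $\chi'$ be one of the functionals of $E'$. The random variables $c(-g,\cdot)$ and $-c(g,\cdot)$ have the same law. So, after passing to a subsequence and possibly replacing $(g_k,\gamma)$ by $(-g_k,\gamma^{-1})$, we may assume that
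\[\mu\{x:\chi'(c(g_k,x))\le0\}\ge1/2\quad\forall k .\]
We may also assume that $g_k/|g_k|$ tends to $v$ or to $-v$. The two cases are identical, so suppose that the limit is $v$.

Draw $(x,u,D,u')$ from $\lambda_+$. Let $(x_k,u_k,D_k,u'_k)$ be its image under \eqref{eq:push} with $g=g_k$. The components of $u_k$ outside $E$ tend to $0$. Since $\a$ is mixing and the law of $x$ is absolutely continuous, $(x_k,u_k)$ converges in law to $\mu\otimes\gamma_*\varpi_+$.

By Proposition \ref{prop:M}, the components of $u'_k$ outside $E'$ tend to $0$ in probability. On the event $\chi'(c(g_k,x))\le0$, its $E'$-component has norm at most $|u'|$. The probability of this event is at least some constant $2c_0>0$, because the law of $x$ is equivalent to $\mu$.

The laws of $x_k$ and $x_k+u_k$ are absolutely continuous with respect to $\mu$, uniformly in $k$. So we can choose $C_0$ and $\eps$, and then $X^1$ and $D_0$ from Lemma \ref{lem:D}, with the following property. For each $\eta>0$ and all large $k$, the pair $(x_k,u_k)$ lies with probability at least $c_0$ in
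\begin{multline*}
\mathcal C_\eta:=\{(x,u):\ x,x+u\in X^1,\ |u|\le C_0,\text{ and \eqref{eq:rel} holds}\\
\text{with }|D|\le D_0,\ |u'|\le C_0,\ \operatorname{dist}(u',E')\le\eta\}.
\end{multline*}
These sets are compact, because $\psi$ is continuous on $X^1$, and they decrease to $\mathcal C_0$ as $\eta\downarrow0$. The portmanteau theorem gives $(\mu\otimes\gamma_*\varpi_+)(\mathcal C_0)\ge c_0$. Since $(x,x+u)\in\mathcal R$ whenever $(x,u)\in\mathcal C_0$, this proves \eqref{eq:claim}.

\step{Step 3: A zero--one law.}
By \eqref{eq:claim} and Fubini's theorem, there is $u\in E$ with $u_j\ne0$ such that $m(\gamma u)>0$ for a set of $\gamma\in\Gamma^0$ of positive Haar measure.

The indicator of $\{(x,\gamma)\in X\times\Gamma^0:(x,x+\gamma u)\in\mathcal R\}$ is invariant under the diagonal action of $\a^{\bar g_k}$, for large $k$. These maps converge to the identity on $\Gamma^0$, and they are mixing on $X$. Taking a weak limit in $L^2_{\mathrm{loc}}$ shows that this indicator equals $m(\gamma u)$ almost everywhere. Hence $\gamma u\in\mathcal V$ for a set of $\gamma\in\Gamma^0$ of positive measure.

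\step{Step 4: Filling a subspace.}
Let $V$ be the span of the tangent spaces of the orbit $\Gamma^0u$. This orbit lies in a coset of $V$, and $V$ has nonzero projection to $E_j$. For large $l$, the analytic map $(\gamma_1,\dots,\gamma_l)\mapsto\sum_i\gamma_iu$ into a coset of $V$ is a submersion at some point, and therefore almost everywhere. So $\mathcal V$ contains a subset of positive measure of a coset of $V$. By Steinhaus's theorem, $V\subseteq\mathcal V$.

The largest linear subspace of $\mathcal V$ is $\a$-invariant, so it is a sum of some of the $E_i$. It contains $V$, so it contains $E_j$.
\end{proof}

\section{Completion of the proofs}\label{sec:end}

We use the following theorem of Katok, Katok and Schmidt \cite[Section 5]{KKS}. \emph{Consider two $\Z^2$-actions by toral automorphisms in which every non-identity element is ergodic. Then every measurable conjugacy between them, for the Haar measures, agrees almost everywhere with an affine isomorphism.}

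\begin{proof}[Proof of Theorem A]
\step{Step 1: A cocycle for translations.}
Let $V'$ be a proper $\a'$-invariant subspace of $\R^{d'}$. The affine group $\Z^2\ltimes V'$ acts freely at almost every point of $X'$. Indeed, $V'$ contains no nonzero integer vector, by \eqref{eq:liou}. If $D\ne0$, then $\a'^D-\mathrm{id}$ preserves $\mu'$, so the preimage under it of the null subgroup $V'\bmod\Z^{d'}$ is null.

Hence, for $u$ in a coarse space $E$, Proposition \ref{prop:leaves} gives a unique element $\Theta(u,x)\in\Z^2\ltimes E'$ which maps $\psi(x)$ to $\psi(x+u)$. There are at least three coarse spaces, so the sum of any two is proper. By uniqueness, $\Theta$ is a cocycle on each coarse space, and
\[\Theta(\tilde u,x+u)\Theta(u,x)=\Theta(u,x+\tilde u)\Theta(\tilde u,x)\]
when $u$ and $\tilde u$ lie in two different coarse spaces. So $\Theta$ extends to a measurable cocycle for the action of $\R^d$ on $X$ by translation.

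Let $D(u,x)\in\Z^2$ be the first component of $\Theta(u,x)$. This is an additive cocycle. By \eqref{eq:push}, applied to each coarse component of $u$ in turn,
\begin{equation}\label{eq:equi}
D(\a^gu,\a^gx)=D(u,x)+c(g,x+u)-c(g,x).
\end{equation}

\step{Step 2: Straightening $\psi$.}
For $\xi\in\Z^d$, the cocycle identity shows that $D(\xi,\cdot)$ is invariant under all translations. So it is a constant $D(\xi)$, which is additive in $\xi$. By \eqref{eq:equi}, $D(\a^g\xi)=D(\xi)$. Since $(\a^g-\mathrm{id})\Z^d$ has finite index in $\Z^d$ for $g\ne0$, it follows that $D(\xi)=0$ for all $\xi$.

Thus $D$ descends to a cocycle for the action of $X$ on itself. By Fubini's theorem, there is a measurable $k:X\to\Z^2$ with $D(u,x)=k(x+u)-k(x)$ for almost every $(u,x)$. Now \eqref{eq:equi} says that
\[c(g,x)-k(\a^gx)+k(x)\]
does not depend on $x$. It is therefore a homomorphism $\Z^2\to\Z^2$, and it equals $M$ by Proposition \ref{prop:M}. So $M$ is integral, and $\psi_1(x):=\a'^{-k(x)}\psi(x)$ satisfies
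\[\psi_1\circ\a^g=\a'^{Mg}\circ\psi_1 .\]

\step{Step 3: Invertibility.}
The same argument for $\Phi^{-1}$ gives a map $\psi'_1$ and an integral matrix $M'$. As in \eqref{eq:inv}, we have $\psi_1'\psi_1(x)=\a^{e(x)}x$ for some measurable $e$. Equivariance gives $e\circ\a^g-e=M'Mg-g$. The left side is tight as $g$ varies, so $M'M=\mathrm{id}$. Then $e$ is invariant, and hence constant. The same applies to $\psi_1\psi'_1$.

So $\psi_1$ is invertible and $M\in\GL_2(\Z)$. The measure $(\psi_1)_*\mu$ is invariant and absolutely continuous, so it equals $\mu'$. By the theorem quoted above, $d=d'$ and $\psi_1(x)=Lx+t$ with $L\in\GL_d(\Z)$. Equivariance gives $L\a^g=\a'^{Mg}L$ and shows that $t$ is fixed by $\a'$. We have $M\Sigma M^{\mathsf T}=\Sigma'$ because $M\in\mathcal O$. The two remaining formulas follow from Proposition \ref{prop:orbit}, after replacing $f$ by $f+k(x)$.
\end{proof}

\begin{proof}[Proof of Corollary B]
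Here $\Sigma=\Sigma'$ is scalar. So the matrix $M$ from Theorem A is both orthogonal and integral, and hence is a signed permutation matrix. Thus $L$ conjugates the two sets.

Conversely, suppose that $L$ conjugates the two sets. Then $L\a^gL^{-1}=\a'^{Mg}$ for a signed permutation matrix $M$. The map $((\omega_i)_i,x)\mapsto((M\omega_i)_i,Lx)$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary C]
A Markov partition codes $A$ by a mixing subshift with a Gibbs measure. In this coding, $\tau$ is H\"older cohomologous to a function of the past \cite{Bow}, and cohomologous cocycles give isomorphic skew products. Identifying $N_\a$ with $[0,1)^2\times\T^d$ then shows that $G_\a$ is isomorphic to a system $F_\a$ of type II. So Theorem A applies, and $(v,x)\mapsto(Mv,Lx)$ descends to a diffeomorphism $N_\a\to N_{\a'}$.

Suitable functions $\tau$ exist. Choose four periodic orbits of $A$ and a common period for them. Choose a trigonometric polynomial $\tau$ of mean zero whose sums along these orbits, over that period, are $(0,0)$, $(1,0)$, $(0,1)$ and $(\sqrt2,\sqrt3)$. If $e^{i\langle\xi,\tau\rangle}$ is cohomologous to a constant, then $\xi_1$, $\xi_2$ and $\sqrt2\xi_1+\sqrt3\xi_2$ all lie in $2\pi\mathbb Q$. This forces $\xi=0$.

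Finally, let $\mathfrak o$ be the ring of integers of a totally real cubic field. Choose two independent units which are congruent to $1$ modulo $k!$. For $1\le m\le k$, they act on the lattice $\Z+m\mathfrak o$; call this action $\a_m$. These actions are conjugate over $\mathbb Q$. So there are equivariant finite covers between their tori in all directions, and these give the required factor maps.

The ring of integer matrices commuting with $\a_m$ is $\Z+m\mathfrak o$, and these rings have different discriminants. So no two of the actions are conjugate over $\Z$, even after an automorphism of $\Z^2$.
\end{proof}

\begin{proof}[Proof of Corollary D]
The two squares agree because the signs cancel in pairs. The sets in Corollary B are not conjugate, because their determinants differ.

For the second assertion, suppose that $\Psi^2=F:=F_{A_1,A_2}$. Then $\Psi$ commutes with $F$, so Theorem A applies to it. Conjugation by $L$ is an automorphism of the cubic field, and is therefore trivial. So $L$ is multiplication by a unit, and $L=\pm\a^l$ for some $l\in\Z^2$.

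Apply the formula $x\circ\Psi=\a^f(Lx+t)$ twice, and compare the result with $x\circ F=\a^\s x$. This gives
\[\s=f\circ\Psi+f+2l\]
almost everywhere. The two coordinates of $\s$ always have odd sum. So $u:=(-1)^{f_1+f_2}$ satisfies $u\circ\Psi=-u$. Then $u$ is a non-constant $F$-invariant function, which contradicts ergodicity.
\end{proof}

\section{Further questions and directions}\label{sec:questions}

\subsection{Transient walks}

The skew products of centred walks on $\Z^k$ with Cartan actions are non-Bernoulli for every $k$ \cite{DDKN}. Section \ref{sec:orbit} needs recurrence, so our proof is limited to $k=2$. It would be interesting to know whether the analog of Corollary B holds for $k\ge3$.

\subsection{Other sceneries and factor maps}

For Weyl chamber flows on compact quotients of $\mathrm{SL}_3(\R)$, one would expect the isomorphism class of the skew product to determine the lattice. Sections \ref{sec:leaves} and \ref{sec:end} use the commutativity of the torus, and we have not proved this.

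We have also used the invertibility of $\Phi$ in Sections \ref{sec:orbit} and \ref{sec:linear}. It is natural to ask whether every factor map between two of our systems comes from a finite cover of tori.

\end{document}
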